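\documentclass[1p]{elsarticle}
\usepackage{amsfonts, amssymb, amsthm, amsmath}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{thm}{section}
\def\pf{\noindent\emph{Proof: }}
\def\eop{\hfill$\square$\medskip}
\newcommand{\OO}{\mathcal O}
\newcommand{\ida}{\mathfrak a}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}

\title{Torsion of Varieties of General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast the torsion of the N\'eron--Severi group of a smooth complex projective variety of general type can grow with the canonical volume. The order of the torsion is at most exponential in the volume, with a base depending only on the dimension. Exponential growth occurs in every dimension at least two. The main step is a bound on the size of a subgroup along which a theta divisor is very singular.
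\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

For a smooth complex projective variety $X$, the following three numbers agree:
\begin{itemize}
\item the order of the torsion subgroup of $H_1(X,\mathbb Z)$,
\item the order of the torsion subgroup of the N\'eron--Severi group of $X$,
\item the number of connected components of the group of numerically trivial line bundles on $X$.
\end{itemize}
Call this number $T(X)$. The problem studied here is to find the true size of $T(X)$ in terms of numerical invariants of $X$. This section gives the answer, together with an example and an outline of the argument.

The basic numerical invariant of a variety of dimension $n$ is its canonical volume
\[\vol(X):=\limsup_{k\to\infty}\frac{n!\,h^0(X,kK_X)}{k^n}.\]
The volume is positive exactly when $X$ is of general type, and it equals $K_X^n$ when $K_X$ is nef.

\begin{thm}\label{main}
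For each $n\geq 2$ there is a constant $c_n$ so that every smooth complex projective variety $X$ of general type and dimension $n$ satisfies
\[T(X)\leq 2^{\,c_n\vol(X)}.\]
We may take $c_2=400$. A surface $S$ with ample canonical bundle satisfies $T(S)\leq 2^{68K_S^2}$.
\end{thm}

No effort has been made to optimize the constants. The linear dependence of $\log T(X)$ on the volume cannot be improved, as we can see from a standard kind of quotient of a product of curves (see \cite{Catanese} for this class of surfaces).

\begin{example}[Exponentially large torsion]\label{sharp}
Let $e_1,\dotsc,e_4$ be a basis of $H=(\mathbb Z/2)^4$, and let $e$ be their sum. Let $D\to\mathbb P^1$ be an $H$-cover with five branch points and local monodromies $e_1,\dotsc,e_4,e$. Let $C\to \mathbb P^1$ be an $H$-cover with $8k$ branch points, so that each of the four elements $e+e_i$ is the local monodromy at $2k$ of them. Both curves are connected, $\deg K_D=8$, and $\deg K_C=64k-32$.

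No nonzero element of $H$ has a fixed point on both curves. So $S:=(C\times D)/H$ is a smooth surface with ample canonical bundle, and
\[K_S^2=64k-32,\qquad b_1(S)=0.\]
The group $\pi_1(S)$ surjects onto the orbifold fundamental group of $C/H$, whose abelianization is $(\mathbb Z/2)^{8k-1}$. Therefore
\[T(S)\geq 2^{8k-1}\geq 2^{K_S^2/8}.\]
Multiplying $S$ by $n-2$ curves of genus $2$ leaves $T$ unchanged, and multiplies the volume by a constant depending only on $n$.
\end{example}

For surfaces with small invariants, the study of $T$ is classical. For instance, a minimal surface of general type with $K^2=1$ has $T\leq 5$; see \cite{Reid} and \cite[Chapter VII]{BHPV}. One classical tool is to apply Noether's inequality to unramified covers, which works when $K^2<2\chi(\OO)$ but says nothing outside this range. In Riemannian geometry, Bader, Gelander and Sauer \cite{BGS} bound the logarithm of the torsion in homology linearly in the volume, for manifolds with normalized bounded negative sectional curvature and dimension other than $3$. Theorem \ref{main} is an analogue of their theorem for $H_1$. When $K_X$ is ample, it concerns K\"ahler--Einstein manifolds for which only the Ricci curvature is controlled.

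For arbitrary smooth varieties in $\mathbb P^r$ defined by equations of degree at most $d$, Kweon \cite{Kweon} gave explicit bounds on the torsion of the N\'eron--Severi group by counting components of spaces of divisors. The logarithms of his bounds are powers of $d$ with exponents that grow faster than linearly in $r$. Over $\mathbb C$, Theorem \ref{main} gives an exponent which is at most $r$.

\begin{thm}\label{equations}
Let $X\subset\mathbb P^r_{\mathbb C}$ be a smooth variety of dimension at least $2$ and codimension $c\geq 1$, cut out as a scheme by equations of degree at most $d$. Then
\[\log_2T(X)\leq 748\,c^2d^2\deg X\leq 748\,c^2d^{\,c+2}.\]
\end{thm}

To see how the proof works, consider a surface $S$ with $K=K_S$ ample, and a smooth curve $C\in|5K|$. The genus of $C$ is $g=15K^2+1$, and $3K|_C$ has degree $g-1$. The numerically trivial line bundles $\tau$ on $S$ form a subgroup $G$ of the Jacobian of $C$, and Riemann--Roch on $S$ gives
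\[h^0(C,3K+\tau)\geq 3K^2+1>g/5.\]
So a theta divisor $\Theta$ has multiplicity greater than $g/5$ at every point of $G$. The ideal generated by all $G$-translates of $\Theta$ then has log canonical threshold less than $5$, however large $g$ is.

This ideal provides a $G$-invariant union $Z$ of log canonical centers. Suppose for simplicity that $G$ is finite. A vanishing theorem implies that $|\chi(\OO_Z)|\leq 20^g$. On the other hand, $G$ acts freely on $Z$, so $|G|$ divides $\chi(\OO_Z)$. Finally, $\chi(\OO_Z)\neq 0$ if we choose $C$ so that its Jacobian is simple. Therefore $|G|\leq 20^g$.

Several of these ingredients come from earlier work. The use of vanishing theorems to study singularities of theta divisors is due to Koll\'ar \cite{Kollar} and to Ein and Lazarsfeld \cite{EL}. Intersecting translates of a divisor is a familiar device from zero estimates such as \cite{Philippon}. Using multiplication maps to make sense of rational multiples of a polarization appears in work of Barja \cite{Barja} and of Jiang and Pareschi \cite{JP}. The simplicity statement in section \ref{curves} is a variant of a known fact about hyperplane sections, for which see Ciliberto and van der Geer \cite{CG}.

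For a surface, Theorem \ref{main} bounds all of the torsion in integral homology. In higher dimensions, our argument does not bound the torsion in $H_i(X,\mathbb Z)$ for $2\leq i\leq 2n-3$.

\section{Numerically trivial line bundles}

All varieties are over $\mathbb C$. We shall often write line bundles additively.

\begin{defn}[$\Pic^\tau$]
For a smooth projective variety $X$, let $\Pic^\tau(X)$ be the group of numerically trivial line bundles. Its identity component is $\Pic^0(X)$.
\end{defn}

The exponential sequence identifies $\Pic^\tau(X)/\Pic^0(X)$ with the torsion subgroup of $H^2(X,\mathbb Z)$, which is dual to the torsion subgroup of $H_1(X,\mathbb Z)$. This is why the three descriptions of $T(X)$ agree. Note that $T(X)$ and $\vol(X)$ are birational invariants of smooth projective varieties.

\begin{lemma}\label{restriction}
Let $X$ be a smooth projective variety of dimension $n\geq2$, and let $Y\subset X$ be a smooth divisor which is nef and big. Then $Y$ is connected, and the restriction map $\Pic^\tau(X)\to\Pic^\tau(Y)$ is injective. If $n\geq 3$, then $T(X)$ divides $T(Y)$.
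\end{lemma}

\pf
For $\tau\in\Pic^\tau(X)$, the Kawamata--Viehweg vanishing theorem gives $H^i(X,\tau-Y)=0$ for $i<n$. So $H^0(X,\tau)\to H^0(Y,\tau)$ is an isomorphism. Taking $\tau$ trivial shows that $Y$ is connected. If $\tau|_Y$ is trivial, then $\tau$ has a nonzero section, and a numerically trivial line bundle with a nonzero section is trivial.

If $n\geq3$, the same vanishing gives $H^1(X,\OO_X)\cong H^1(Y,\OO_Y)$, so $\Pic^0(X)\to\Pic^0(Y)$ is surjective. Together with injectivity on $\Pic^\tau(X)$, this implies that the map on groups of components is injective.
\eop

\section{Log canonical centers}

Let $A$ be a smooth projective variety, and let $\Delta$ be an effective $\mathbb Q$-divisor on $A$. For a prime divisor $E$ on a smooth birational model $A'\to A$, write $a(E):=1+\ord_EK_{A'/A}$.

\begin{defn}[Log canonical center]
The pair $(A,\Delta)$ is log canonical if $\ord_E\Delta\leq a(E)$ for all $E$. In this case, a log canonical center is the image in $A$ of some $E$ for which equality holds. A center is minimal if it contains no other center.
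\end{defn}

We shall use the following two known theorems.

\begin{thm}[Kawamata, Ambro, Fujino]\label{centers}
Suppose that $A$ is smooth and projective and $(A,\Delta)$ is log canonical.
\begin{enumerate}
\item There are finitely many log canonical centers, and distinct minimal centers are disjoint \cite[Proposition 1.5]{Kaw97}.
\item Each minimal center is normal with rational singularities \cite[Theorem 1.6]{Kaw97}, \cite[Theorem 1]{Kaw98}.
\item Let $Z$ be a union of log canonical centers with its reduced structure, and let $L$ be a line bundle so that $L-K_A-\Delta$ is ample. Then $H^i(A,\mathcal I_Z\otimes L)=0$ for $i>0$ \cite{Ambro}, \cite[Theorem 11.1]{Fujino}.
\end{enumerate}
\end{thm}

\begin{thm}[Ein and Lazarsfeld {\cite[Theorem 3]{EL}}]\label{tori}
Suppose that the Albanese map of a smooth projective variety $V$ is generically finite onto its image, and that $\chi(V,K_V)=0$. Then this image is fibered by translates of a nonzero abelian subvariety.
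\end{thm}

\begin{cor}\label{nonzero}
If $W$ is a proper closed irreducible subvariety of a simple abelian variety $B$, and $W$ has rational singularities, then $\chi(\OO_W)\neq0$.
\end{cor}

\pf
This is clear if $W$ is a point. Otherwise, let $V\to W$ be a resolution, so that $\chi(\OO_W)=\chi(\OO_V)=\pm\chi(V,K_V)$. The birational map $V\to W$ factors through the Albanese image of $V$, so this image maps birationally to $W$. If $\chi(\OO_W)=0$, Theorem \ref{tori} then implies that $W$ contains a translate of a nonzero abelian subvariety of $B$. This is impossible because $B$ is simple and $W\neq B$.
\eop

For the rest of this section, $A$ is an abelian variety of dimension $g$, and $\Theta\subset A$ is an effective divisor defining a principal polarization with class $\theta$. Let $\ida\subsetneq\OO_A$ be the sum of the ideals of some nonempty collection of translates of $\Theta$.

\begin{defn}[Threshold and centers of $\ida$]
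The log canonical threshold $\lambda$ of $\ida$ is the minimum of $a(E)/\ord_E\ida$ over all $E$ with $\ord_E\ida>0$. A center of $\ida$ is the image in $A$ of an $E$ which attains this minimum.
\end{defn}

The minimum is attained on any log resolution of $\ida$, and is a positive rational number. Any translation which preserves $\ida$ permutes its centers.

\begin{lemma}\label{divisor}
For every $x>\lambda$, there is an effective $\mathbb Q$-divisor $\Delta$ so that
\begin{enumerate}
\item $(A,\Delta)$ is log canonical, and its log canonical centers are exactly the centers of $\ida$,
\item $\Delta$ is numerically equivalent to $x'\Theta$ for some $x'<x$.
\end{enumerate}
\end{lemma}

\pf
Choose an integer $k>\lambda$ so that $x':=\lambda(1+2/k)<x$. The ideal $\ida^k$ is a sum of ideals $\OO(-D)$, where each $D$ is a sum of $k$ translates of $\Theta$. The bundle $\OO((k+2)\Theta-D)$ is a translate of $\OO(2\Theta)$, so it is globally generated. Therefore $\ida^k\otimes\OO((k+2)\Theta)$ is globally generated. Let $D_k$ be the divisor of a general section, and set $\Delta:=(\lambda/k)D_k$.

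Take a log resolution $\mu:A'\to A$ of $\ida$, with $\ida\cdot\OO_{A'}=\OO(-F)$. Then $\mu^*D_k=kF+D'$, where $D'$ is a general member of a base point free linear system. By Bertini's theorem,
\[\mu^*\Delta-K_{A'/A}=(\lambda F-K_{A'/A})+(\lambda/k)D'\]
has simple normal crossing support. All its coefficients are at most $1$. As $\lambda/k<1$, its components with coefficient $1$ are those of $\lambda F-K_{A'/A}$. The centers of $(A,\Delta)$ and the centers of $\ida$ are both the images of the irreducible components of intersections of these divisors.
\eop

In particular, the first two parts of Theorem \ref{centers} apply to the centers of $\ida$. The third part gives the next lemma. It will be important that the inequality there holds on a whole real interval, and not only at integers.

\begin{lemma}\label{hilbert}
Let $Z$ be a reduced union of centers of $\ida$, and let
\[p(x):=\int_A\ch(\OO_Z)\,e^{x\theta}\]
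be its Hilbert polynomial. Then
\[0\leq p(x)\leq x^g\qquad\text{for all real }x\geq\lambda.\]
\end{lemma}

\pf
By continuity, it suffices to consider $x=l/k^2>\lambda$, where $l$ and $k$ are positive integers. Choose $\Delta$ as in Lemma \ref{divisor}, and let $\nu:A\to A$ be multiplication by $k$. As $\nu$ is \'etale, $(A,\nu^*\Delta)$ is log canonical, and $Z':=\nu^{-1}(Z)$ is a reduced union of its log canonical centers.

We have $\nu^*\theta=k^2\theta$, so $l\Theta-\nu^*\Delta$ is ample. As $K_A=0$, Theorem \ref{centers} implies that $\mathcal I_{Z'}(l\Theta)$ has no higher cohomology. Therefore
\[\chi(\OO_{Z'}(l\Theta))=h^0(A,\OO(l\Theta))-h^0(A,\mathcal I_{Z'}(l\Theta))\]
lies between $0$ and $h^0(A,\OO(l\Theta))=l^g$. On the other hand, Riemann--Roch gives
\[\chi(\OO_{Z'}(l\Theta))=\int_A\nu^*\left(\ch(\OO_Z)e^{x\theta}\right)=k^{2g}p(x).\]
Dividing by $k^{2g}$ completes the proof.
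\eop

\section{Subgroups of theta divisors}

\begin{thm}\label{theta}
Let $\Theta$ be an effective divisor defining a principal polarization on an abelian variety $A$. Let $G\subset A$ be a closed algebraic subgroup with identity component $G^0$. Suppose that
\begin{enumerate}
\item $A/G^0$ is a simple abelian variety of dimension $h\geq1$,
\item $\Theta$ has multiplicity at least $m\geq1$ at every point of $G$.
\end{enumerate}
Then
\[|G/G^0|\leq\frac14\left(\frac{4h}m\right)^h.\]
\end{thm}

\pf
Let $g=\dim A$, and let $\ida$ be the sum of the ideals of $\Theta+\gamma$ for all $\gamma\in G$. This ideal is $G$-invariant. Each $\Theta+\gamma$ has multiplicity at least $m$ along $G^0$. So the divisor $E$ obtained by blowing up $G^0$ satisfies $\ord_E\ida\geq m$ and $a(E)=h$. (If $h=1$, take $E=G^0$.) The log canonical threshold of $\ida$ therefore obeys
\begin{equation}\label{lct}\lambda\leq h/m.\end{equation}

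Let $W$ be a minimal center of $\ida$, and let $Z$ be the reduced union of all $G$-translates of $W$. Each translate is again a minimal center. So there are finitely many of them, they are disjoint, and each is preserved by the connected group $G^0$. Writing $\pi:A\to B:=A/G^0$ for the quotient map, we have
\[Z=\pi^{-1}(\bar Z),\]
where $\bar Z$ is a finite disjoint union of translates of $\bar W:=\pi(W)$.

The variety $\bar W$ is a proper subvariety of $B$, because $W=\pi^{-1}(\bar W)$ is contained in $\Theta$. It has rational singularities, because $W$ does and $W\to\bar W$ is smooth and surjective. Corollary \ref{nonzero} gives $\chi(\OO_{\bar W})\neq0$, and so $\chi(\OO_{\bar Z})\neq0$.

The finite group $\Gamma:=G/G^0\subset B$ preserves $\bar Z$. Hence $\OO_{\bar Z}$ is the pullback of $\OO_{\bar Z/\Gamma}$ under the isogeny $B\to B/\Gamma$, and Riemann--Roch gives $\chi(\OO_{\bar Z})=|\Gamma|\,\chi(\OO_{\bar Z/\Gamma})$. It follows that
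\begin{equation}\label{lower}|\Gamma|\leq|\chi(\OO_{\bar Z})|.\end{equation}

We shall now bound the right hand side. With $p$ as in Lemma \ref{hilbert}, define $s(u):=u^gp(1/u)$. As $\ch(\OO_Z)=\pi^*\ch(\OO_{\bar Z})$ and $\dim B=h$,
\[s(u)=\sum_{j=0}^hu^j\int_A\pi^*\ch_j(\OO_{\bar Z})\,\frac{\theta^{g-j}}{(g-j)!}.\]
The class $\ch_h(\OO_{\bar Z})$ is $\chi(\OO_{\bar Z})$ times the class of a point. So $s$ is a real polynomial of degree $h$ with leading coefficient
\[b=\chi(\OO_{\bar Z})\int_{G^0}\frac{\theta^{g-h}}{(g-h)!}.\]
The last integral is the positive integer $h^0(G^0,\OO(\Theta)|_{G^0})$, so (\ref{lower}) gives $|\Gamma|\leq|b|$.

Lemma \ref{hilbert} says that $|s(u)-\frac12|\leq\frac12$ for $0\leq u\leq1/\lambda$. By Chebyshev's theorem, a monic real polynomial of degree $h$ attains an absolute value of at least $2(\ell/4)^h$ on any closed interval of length $\ell$. Therefore
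\[2|b|(4\lambda)^{-h}\leq\frac12.\]
So $|\Gamma|\leq\frac14(4\lambda)^h$, and the theorem follows from (\ref{lct}).
\eop

\section{Curves and monodromy}\label{curves}

To apply Theorem \ref{theta} to a surface $S$, we need a curve $C\subset S$ so that $\Pic^0(C)/\Pic^0(S)$ is simple. A very general member of a very ample linear system will do. However, multiples of $K_S$ are not ample if $S$ contains $(-2)$-curves, so we shall need the following more flexible notion.

\begin{defn}[Admissible line bundle]\label{admissible}
A line bundle $L$ on a smooth projective surface $S$ is admissible if it is big and base point free, and $L=L_1+L_2$, where
\begin{enumerate}
\item $L_1$ has a nonzero section $s_1$, with (possibly empty) reduced zero set $D$,
\item the sections of $L_2$ define an injective immersion of $S\setminus D$ into projective space.
\end{enumerate}
\end{defn}

For example, a very ample line bundle is admissible with $L_1$ trivial.

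\begin{lemma}\label{simple}
If $L$ is admissible, then there is a smooth connected curve $C\in|L|$ so that $\Pic^0(C)/\Pic^0(S)$ is either zero or simple.
\end{lemma}

\pf
We shall run the classical Lefschetz argument on a family of curves which are all smooth along $D$. Choose a section $s_0$ of $L$ whose restriction to $D$ has only simple zeros, all at smooth points of $D$. A general section has this property by Bertini's theorem. For $u$ in the vector space $P:=H^0(S,L_2)$, define
\[C_u:=\{s_0+s_1u=0\}.\]
As $s_0+s_1u$ restricts to $s_0$ on $D$, each $C_u$ is smooth at its points on $D$. Let $\Sigma\subset P$ be the closed set of $u$ for which $C_u$ is not a smooth curve.

First we describe $\Sigma$. Let $f:=s_0/s_1$, which is a section of $L_2$ over $S\setminus D$. Then $\Sigma$ is the image of
\[I:=\{(y,u)\in(S\setminus D)\times P:\ f+u\text{ vanishes to order at least $2$ at }y\}.\]
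Sections of $L_2$ realize all $1$-jets on $S\setminus D$. So $I$ is an affine bundle over $S\setminus D$, smooth and irreducible of dimension $\dim P-1$. Therefore $\Sigma$ is irreducible and $\Sigma\neq P$.

Suppose that $\Sigma$ is a hypersurface, and let $u$ be a general point of $\Sigma$. At each $(y,u)\in I$ over $u$, the derivative of $I\to P$ is injective. The kernel of this derivative is the kernel of the Hessian of $f+u$ at $y$, so $y$ is an ordinary node of $C_u$. The image of this derivative is
\[T_u\Sigma=\{v\in P:\ v(y)=0\}.\]
This hyperplane determines $y$, because $L_2$ separates points of $S\setminus D$. So $C_u$ has exactly one node, and a disk transverse to $\Sigma$ at $u$ is a Lefschetz degeneration.

Now let $u$ be a very general point of $P\setminus\Sigma$, and set $C:=C_u$. This curve is connected by Lemma \ref{restriction}. Let $\Pi$ be the monodromy group of our family over $P\setminus\Sigma$, acting on $V:=H^1(C,\mathbb Q)$. If $\Sigma$ is a hypersurface, then $\pi_1(P\setminus\Sigma)$ is generated by meridians of $\Sigma$, which are all conjugate. By the Picard--Lefschetz formula, $\Pi$ is generated by transvections
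\[T_\delta(v)=v\pm\langle v,\delta\rangle\delta,\]
where the vanishing cycles $\delta$ form a single $\Pi$-orbit up to sign. If $\Sigma$ has higher codimension, $\Pi$ is trivial, and we take the set of vanishing cycles to be empty. In either case, if $V_1$ is the span of the vanishing cycles, then $V^\Pi=V_1^\perp$.

The total space of our family is irreducible, and its projection to $S$ is birationally an affine bundle. So the first cohomology of any smooth compactification is pulled back from $S$. The global invariant cycle theorem \cite[Th\'eor\`eme 4.1.1]{DeligneII} says that $V^\Pi$ is the image of this cohomology, so
\[V_1^\perp=H^1(S,\mathbb Q).\]
This is a sub-Hodge structure of $V$, so the intersection form is nondegenerate on it. Hence $V=H^1(S,\mathbb Q)\oplus V_1$ as Hodge structures, and the form is nondegenerate on $V_1$. The abelian variety $\Pic^0(C)/\Pic^0(S)$ corresponds up to isogeny to $V_1$.

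It remains to show that any nonzero sub-Hodge structure $V'\subset V_1$ equals $V_1$. As $u$ is very general, a finite index subgroup of $\Pi$ lies in the Mumford--Tate group of $V$ \cite[Proposition 7.5]{DeligneK3}, and so preserves $V'$. In particular, some positive power of each $T_\delta$ preserves $V'$. This means that each $\delta$ either lies in $V'$ or is orthogonal to $V'$. In both cases $T_\delta$ itself preserves $V'$, so $V'$ is $\Pi$-invariant. By nondegeneracy on $V_1$, some $\delta$ is not orthogonal to $V'$. This $\delta$ lies in $V'$, and so does its whole orbit. Therefore $V'=V_1$.
\eop

\section{Surfaces}

\begin{thm}\label{surface bound}
Let $S$ be a smooth projective surface, and let $M$ be a line bundle so that $L:=2M-K_S$ is admissible and $K_S\cdot L<L^2$. Set
\[g:=1+\frac{L^2+K_S\cdot L}2,\qquad m:=\chi(M)=\chi(\OO_S)+\frac{L^2-K_S^2}8.\]
If $m>0$, then
\[T(S)\leq\frac14\left(\frac{4g}m\right)^g.\]
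\end{thm}

\pf
Choose $C\in|L|$ as in Lemma \ref{simple}. It has genus $g$, and $K_C=2M|_C$, so $M|_C$ has degree $g-1$. Therefore
\[\Theta:=\{\xi\in\Pic^0(C):\ h^0(C,M|_C+\xi)>0\}\]
defines the principal polarization of $A:=\Pic^0(C)$. By Riemann's singularity theorem, the multiplicity of $\Theta$ at $\xi$ is $h^0(C,M|_C+\xi)$.

Lemma \ref{restriction} identifies $\Pic^\tau(S)$ with a closed subgroup $G\subset A$, and $|G/G^0|=T(S)$. Let $\tau\in\Pic^\tau(S)$. The bundle $M-L=K_S-M$ has negative intersection with the nef bundle $L$. So
\[h^0(S,M+\tau-L)=0,\qquad h^2(S,M+\tau)=h^0(S,K_S-M-\tau)=0.\]
It follows that
\[h^0(C,(M+\tau)|_C)\geq h^0(S,M+\tau)\geq\chi(M+\tau)=m.\]
So $\Theta$ has multiplicity at least $m$ along $G$. This also shows that $m\leq g$, so the claimed bound is at least $1$.

If $A=G^0$, then $T(S)=1$ and we are done. Otherwise, apply Theorem \ref{theta} with $h=\dim A/G^0\leq g$.
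\eop

We shall use the following standard facts about a minimal surface $S$ of general type, with $K=K_S$ and $\chi=\chi(\OO_S)$. They may be found in \cite{Bombieri} or \cite[Chapter VII]{BHPV}.
\begin{itemize}
\item $K^2\geq1$, $\chi\geq1$, and $2p_g\leq K^2+4$.
\item $h^0(S,kK)=\chi+\binom k2K^2$ for $k\geq2$.
\item $K$ is the pullback of a line bundle on the canonical model, which is obtained by contracting the $(-2)$-curves. For $k\geq5$, the system $|kK|$ is base point free and embeds the canonical model.
\end{itemize}

\begin{lemma}\label{thirteen}
On a minimal surface of general type, $13K$ is admissible.
\end{lemma}

\pf
Take $L_1=8K$ and $L_2=5K$. We need a nonzero section of $8K$ which vanishes on all $(-2)$-curves. This imposes one linear condition for each singular point of the canonical model. By the Hodge index theorem, there are at most $h^{1,1}(S)-1$ such points. Noether's formula and the inequality $2p_g\leq K^2+4$ give
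\[h^{1,1}(S)-1=8\chi+2p_g+1-K^2\leq8\chi+5.\]
The integer $\chi$ is at most $1+p_g\leq K^2/2+3$, so $\chi\leq3K^2$. Therefore
\[8\chi+5\leq\chi+26K^2<\chi+28K^2=h^0(S,8K),\]
and the required section exists.
\eop

\begin{cor}\label{surfaces}
A surface $S$ of general type satisfies $T(S)\leq2^{400\vol(S)}$. If $K_S$ is ample, then $T(S)\leq2^{68K_S^2}$.
\end{cor}

\pf
We may assume that $S$ is minimal, so $\vol(S)=K^2$. By Lemma \ref{thirteen}, Theorem \ref{surface bound} applies with $M=7K$ and $L=13K$. Here $g=1+91K^2$ and $m=\chi+21K^2$, so $g/m\leq13/3$ and
\[T(S)\leq\frac14\left(\frac{52}3\right)^{1+91K^2}\leq2^{400K^2}.\]
If $K$ is ample, then $5K$ is very ample, and we may use $M=3K$ and $L=5K$ instead. Now $g=1+15K^2$ and $m=\chi+3K^2$, so $g/m\leq5$ and
\[T(S)\leq\frac14\,20^{1+15K^2}\leq2^{68K^2}.\]
\eop

\section{Higher dimensions}

To finish the proof of Theorem \ref{main}, we shall cut $X$ down to a surface while keeping linear control on the volume. This uses two more known theorems.

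\begin{thm}[Hacon and McKernan \cite{HM}, Takayama \cite{Takayama}, following Tsuji]\label{birational}
For each $n$ there is a positive integer $r_n$ so that $|r_nK_X|$ defines a birational map for every smooth projective $n$-dimensional variety $X$ of general type.
\end{thm}

\begin{thm}[Kawamata \cite{Kaw99}]\label{extension}
Let $Y$ be a smooth irreducible divisor on a smooth projective variety $X$. Suppose that $K_X+Y$ is $\mathbb Q$-linearly equivalent to the sum of an ample $\mathbb Q$-divisor and an effective $\mathbb Q$-divisor whose support does not contain $Y$. Then
\[H^0(X,k(K_X+Y))\longrightarrow H^0(Y,kK_Y)\]
is surjective for all $k\geq2$.
\end{thm}

\begin{lemma}\label{cut}
Let $X$ be a smooth projective variety of general type and dimension $n\geq3$. Then there is a smooth projective variety $Y$ of general type and dimension $n-1$ so that $T(X)$ divides $T(Y)$ and
\[\vol(Y)\leq\frac{(2r_n+1)^n}n\vol(X).\]
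\end{lemma}

\pf
After replacing $X$ by a birational model, we may assume that the moving part $|N|$ of $|r_nK_X|$ is base point free. It is big by Theorem \ref{birational}. Let $Y\in|N|$ be general. Then $Y$ is smooth, and by Lemma \ref{restriction} it is connected and $T(X)$ divides $T(Y)$.

As $K_X$ is big, $K_X\sim_{\mathbb Q}H+E$ with $H$ ample and $E$ effective. The general divisor $Y$ is not in the support of $E$. Then $K_X+Y\sim_{\mathbb Q}(H+N)+E$ with $H+N$ ample. So Theorem \ref{extension} applies, and restricting this decomposition to $Y$ shows that $K_Y$ is big.

Fix $k\geq2$, and filter $H^0(X,kK_X+2kY)$ by the subspaces $H^0(X,kK_X+(k+j)Y)$ for $0\leq j\leq k$. For $1\leq j\leq k$, the $j$th successive quotient is the image of the restriction map
\[H^0(X,k(K_X+Y)+jN)\longrightarrow H^0(Y,kK_Y+jN).\]
Choose a section $s$ of $N$ which does not vanish identically on $Y$. By Theorem \ref{extension}, the above image contains $s^jH^0(Y,kK_Y)$. As $r_nK_X-N$ is effective, we get
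\[k\,h^0(Y,kK_Y)\leq h^0(X,kK_X+2kN)\leq h^0(X,k(2r_n+1)K_X).\]
Multiplying by $(n-1)!/k^n$ and letting $k\to\infty$ gives the bound on $\vol(Y)$.
\eop

\noindent\emph{Proof of Theorem \ref{main}: }
The case $n=2$ is Corollary \ref{surfaces}. The general case follows by induction using Lemma \ref{cut}, with $c_n:=c_{n-1}(2r_n+1)^n/n$.
\eop

The variety in Theorem \ref{equations} need not be of general type. We shall replace it by a surface with ample canonical bundle and the same first homology.

\medskip

\noindent\emph{Proof of Theorem \ref{equations}: }
Let $S\subset\mathbb P^{c+2}$ be a general linear section of $X$ of dimension $2$, with hyperplane class $H$. By the Lefschetz hyperplane theorem, $T(S)=T(X)$. Also $H^2=\deg X\leq d^c$ by B\'ezout's theorem.

The surface $S$ is cut out as a scheme by equations of degree $d$, so its conormal bundle twisted by $dH$ is globally generated. Taking determinants, $(cd-c-3)H-K_S$ is nef. Let $R:=K_S+4H$, which is ample because $H$ is very ample. Then $cdH-R$ is nef, so
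\[R\cdot H\leq cd\deg X,\qquad R^2\leq c^2d^2\deg X.\]

On $S\times\mathbb P^1$, let $F$ be the class of $S\times\{\text{point}\}$. Let $S'$ be a smooth member of the very ample system $|4H+3F|$. The Lefschetz hyperplane theorem gives $H_1(S',\mathbb Z)\cong H_1(S,\mathbb Z)$. By adjunction, $K_{S'}=(R+F)|_{S'}$ is ample, and
\[K_{S'}^2=(R+F)^2(4H+3F)=3R^2+8R\cdot H\leq11c^2d^2\deg X,\]
where $R^2$ and $R\cdot H$ are computed on $S$. Corollary \ref{surfaces} now gives
\[\log_2T(X)=\log_2T(S')\leq68K_{S'}^2\leq748\,c^2d^2\deg X.\]
\eop

\begin{thebibliography}{99}

\bibitem{Ambro} F. Ambro. Quasi-log varieties. \emph{Proc. Steklov Inst. Math.} 240, 2003.

\bibitem{BGS} U. Bader, T. Gelander and R. Sauer. Homology and homotopy complexity in negative curvature. \emph{J. Eur. Math. Soc.} 22, 2020.

\bibitem{Barja} M. A. Barja. Generalized Clifford--Severi inequality and the volume of irregular varieties. \emph{Duke Math. J.} 164, 2015.

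\bibitem{BHPV} W. Barth, K. Hulek, C. Peters and A. Van de Ven. \emph{Compact complex surfaces}. Second edition, Springer, 2004.

\bibitem{Bombieri} E. Bombieri. Canonical models of surfaces of general type. \emph{Publ. Math. IH\'ES} 42, 1973.

\bibitem{Catanese} F. Catanese. Fibred surfaces, varieties isogenous to a product and related moduli spaces. \emph{Amer. J. Math.} 122, 2000.

\bibitem{CG} C. Ciliberto and G. van der Geer. On the Jacobian of a hyperplane section of a surface. In \emph{Classification of irregular varieties}, Lecture Notes in Math. 1515, Springer, 1992.

\bibitem{DeligneII} P. Deligne. Th\'eorie de Hodge, II. \emph{Publ. Math. IH\'ES} 40, 1971.

\bibitem{DeligneK3} P. Deligne. La conjecture de Weil pour les surfaces K3. \emph{Invent. Math.} 15, 1972.

\bibitem{EL} L. Ein and R. Lazarsfeld. Singularities of theta divisors and the birational geometry of irregular varieties. \emph{J. Amer. Math. Soc.} 10, 1997.

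\bibitem{Fujino} O. Fujino. Fundamental theorems for the log minimal model program. \emph{Publ. Res. Inst. Math. Sci.} 47, 2011.

\bibitem{HM} C. Hacon and J. McKernan. Boundedness of pluricanonical maps of varieties of general type. \emph{Invent. Math.} 166, 2006.

\bibitem{JP} Z. Jiang and G. Pareschi. Cohomological rank functions on abelian varieties. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53, 2020.

\bibitem{Kaw97} Y. Kawamata. On Fujita's freeness conjecture for 3-folds and 4-folds. \emph{Math. Ann.} 308, 1997.

\bibitem{Kaw98} Y. Kawamata. Subadjunction of log canonical divisors, II. \emph{Amer. J. Math.} 120, 1998.

\bibitem{Kaw99} Y. Kawamata. On the extension problem of pluricanonical forms. In \emph{Algebraic geometry: Hirzebruch 70}, Contemp. Math. 241, Amer. Math. Soc., 1999.

\bibitem{Kollar} J. Koll\'ar. \emph{Shafarevich maps and automorphic forms}. Princeton University Press, 1995.

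\bibitem{Kweon} H. J. Kweon. Bounds on the torsion subgroups of N\'eron--Severi groups. \emph{Trans. Amer. Math. Soc.} 374, 2021.

\bibitem{Philippon} P. Philippon. Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs. \emph{Bull. Soc. Math. France} 114, 1986.

\bibitem{Reid} M. Reid. Surfaces with $p_g=0$, $K^2=1$. \emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.} 25, 1978.

\bibitem{Takayama} S. Takayama. Pluricanonical systems on algebraic varieties of general type. \emph{Invent. Math.} 165, 2006.

\end{thebibliography}
\end{document}
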